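\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{\Large\bf Invariant Measures for Undamped Stochastic\\ Navier--Stokes Equations on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An invariant measure is constructed for the Navier--Stokes equations on the whole plane, driven by a steady force and an additive noise which decay in space. No damping, smallness or symmetry is assumed, and the net force need not vanish. The main step is an inequality of Hardy type, which is false for general vector fields on $\R^2$ but holds along solutions after integration in time. It shows that the local energy of a finite energy solution is bounded on average. The invariant measure is carried by fields which have a finite Dirichlet integral and a mean limit at infinity.
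\end{abstract}

{\bf Key words.} Invariant measure, Navier--Stokes equations, unbounded domain, Stokes paradox.

{\bf MSC 2020.} 37L40; Secondary: 60H15, 35Q30, 76D06.

\section{Introduction}

We study the existence of invariant measures for the stochastic Navier--Stokes equations on $\R^2$,
\begin{equation}\label{ns}
du+(u\cdot\nabla u-\nu\Delta u+\nabla p)\,dt=f(x)\,dt+dW,\qquad \dv u=0,
\end{equation}
starting from
\begin{equation}\label{ic}
u(x,0)=u_0(x).
\end{equation}
Here $\nu>0$, $f\in Y$, and $W$ is a Wiener process with values in $Y$, where $Y$ is the Hilbert space of vector fields $g$ such that $(1+|x|)^4\partial^\alpha g\in L^2(\R^2)$ for $|\alpha|\le3$. The elements of $Y$ need not be solenoidal or have zero integral. After rescaling $u$ and $t$ we may, and do, take $\nu=1$.

On {\it bounded domains} and on the torus, invariant measures of \eqref{ns} are well understood; see \cite{fla,hm,ks}. On {\it unbounded domains} in which the Poincar\'e inequality holds, the deterministic attractor was constructed in \cite{rosa}, and invariant measures in \cite{bl,bmo}. On the {\it whole plane}, existence and mixing were obtained in \cite{bef,brf,nz} after adding a damping term $\alpha u$, $\alpha>0$. In all these works the dissipation controls the $L^2$ norm. As far as we know, it has remained open whether the undamped equations on $\R^2$ have an invariant measure for general localized forcing. We prove that they do, for every $f$ and $W$ as above (Theorem \ref{main}).

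Three things make the problem difficult. (i) The energy balance controls only $\|\nabla u\|_{L^2}$, and in the plane this norm does not control the velocity on any bounded set. Even for $f=0$, it gives only the bound $O(\log T)$ for the local energy averaged over $[0,T]$. (ii) The logarithm cannot be removed by a linear argument. If $\int f\,dx\ne0$, the mean velocity of the Stokes flow starting from rest grows like $\log t$, which is a form of the Stokes paradox. (iii) The finite energy class is too small. Unless the net force vanishes identically, no invariant measure has finite mean energy (Lemma \ref{nofinite}).

We overcome these difficulties by proving that, along each path of a finite energy solution,
\begin{equation}\label{hardy0}
\int_0^T\!\!\int_{|x|<1}|u|^2dx\,dt\le c\int_0^T\Big(\|\nabla u\|_{L^2}^2+N(t)^2+(1+t)^{-8/5}\|u\|_{L^2}^2\Big)dt .
\end{equation}
Here $c$ does not depend on $T$, and $N(t)\ge1$ measures the forcing on $[t-1,t+1]$. The reason for \eqref{hardy0} is the following. The velocity near the origin is a sum of contributions from the vorticity at dyadic distances $r$, and the Dirichlet integral bounds only the sum of their squares. If the mean velocity at scale $r$ is large, however, the vorticity at that scale has just arrived from upstream. It has come through a strip of width comparable to $r$, and at a much larger scale $\Lambda r$ this strip is thin. We turn this into a contraction from scale $\Lambda r$ to scale $r$, with an error which is quadratic in $\nabla u$ and can be summed over all scales.

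The closest earlier results concern {\it steady} plane flows with finite Dirichlet integral, whose behavior at infinity was studied in \cite{gw,ami,kpr}. For such flows, Guillod, Korobkov and Ren \cite{gkr} estimated the difference of the mean velocities over two circles by the Dirichlet integral, independently of the ratio of the radii. They used this to construct steady solutions for arbitrary compactly supported forces. Inequality \eqref{hardy0} plays the same role here. The steady theory relies on maximum principles for the vorticity and the Bernoulli pressure at a fixed time, which are not available for \eqref{ns}, so our proof is different. To pass to the limit we use the weak Feller method of Maslowski and Seidler \cite{ms}. Our bound on the velocity at infinity uses the energy equation to measure loss of compactness, as in Ball \cite{ball}, together with a tail estimate. These two tools were combined for stochastic equations on unbounded domains in \cite{wang}. We show that the velocity at infinity is zero if the invariant measure satisfies the energy equation. We do not prove that it always does, and we do not address uniqueness.

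Section 2 contains the function spaces and a criterion for invariant measures. In Section 3 we solve \eqref{ns}--\eqref{ic} for data with finite Dirichlet integral. Inequality \eqref{hardy0} is proved in Section 4, and the invariant measure is constructed in Section 5.

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the pairing of $L^2(\R^2)$, $B(x,r)$ for a disc, $B_r=B(0,r)$, and $\jx=(1+|x|^2)^{1/2}$. The vorticity is $\omega=\curl u$, and $\Pi$ is the Leray projector. A number is called dyadic if it belongs to $\{1,2,4,\dots\}$, and sums over $r$ run over dyadic numbers. The letter $c$ denotes absolute constants. The constants $c_\Lambda$ may depend on $\Lambda$, and the dependence of constants $C$ is stated where they occur.

\section{Preliminaries}

Fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ with integral one, and let $\varphi_r(x)=r^{-2}\varphi(x/r)$. For $r>0$ and $R\ge1$ put
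$$
a_r=\int\varphi_r u\,dx,\qquad
d_r=\int\min\Big\{\frac{|x|}r,\frac r{|x|}\Big\}^{1/2}|\nabla u|^2dx,\qquad
D_R=\int\min\Big\{1,\frac{|x|}R\Big\}^{1/2}|\nabla u|^2dx .
$$
The phase space is the separable Hilbert space
$$
V=\{u\in H^1_{loc}(\R^2;\R^2):\ \dv u=0,\ \nabla u\in L^2\},\qquad \|u\|_V^2=|a_1|^2+\|\nabla u\|^2 .
$$
For $u\in V$, the Fourier transform gives $\|\nabla u\|=\|\omega\|$ and $\|\nabla^2u\|=\|\nabla\omega\|$.

The space $V_0=V\cap L^2$ of fields with finite energy is dense in $V$. Indeed, by removing low frequencies we approximate $\nabla u$ by gradients of elements of $V_0$. The value of $a_1$ is then corrected by the fields $h_k\in V_0$ with
$\hat h_k=(\log k)^{-1}|\xi|^{-2}1_{\{1/k<|\xi|<1\}}\Pi(\xi)e$, $e\in\R^2$. These satisfy $\|\nabla h_k\|\to0$, while $a_1(h_k)$ tends to a fixed nonzero multiple of $e$.

\begin{lem}\label{static}
Let $u\in V$, $r,s>0$, and let $R$ be dyadic. Then
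\begin{gather}
d_s\le\max\{s/r,r/s\}^{1/2}d_r,\qquad \sum_{r\ge R}d_r\le cD_R,\label{s1}\\
\|\nabla u\|_{L^{4/3}(B_{2r})}+\|u-a_r\|_{L^4(B_{2r})}\le c\,r^{1/2}d_r^{1/2},\label{s2}\\
|a_s-a_r|\le c\,d_r^{1/2}\ \text{ if } \tfrac r2\le s\le2r,\qquad |a_s-a_r|^2\le c\big(1+|\log(s/r)|\big)\|\nabla u\|^2,\label{s3}\\
\int\frac{|u||\nabla u|}{(r+|x|)^2}dx\le\frac cr\big(|a_r|d_r^{1/2}+d_r\big),\qquad
\int\frac{|\nabla u|}{(r+|x|)^3}dx\le\frac c{r^2}d_r^{1/2}.\label{s4}
\end{gather}
\end{lem}

\begin{proof}
We obtain \eqref{s1} by comparing the weights. H\"older's inequality and $\int_{B_{2r}}r|x|^{-1}dx\le cr^2$ give the bound for $\nabla u$ in \eqref{s2}, and the Sobolev--Poincar\'e inequality gives the bound for $u-a_r$. The first part of \eqref{s3} follows from \eqref{s2}. The second follows from the first by summing over the intermediate scales, with the Cauchy--Schwarz inequality and $\sum_{k\in\mathbb Z}d_{2^kr}\le c\|\nabla u\|^2$. Finally, let $s=2^kr$ with $k\ge0$. Then $d_s\le2^{k/2}d_r$ and $|a_s-a_r|\le c2^{k/4}d_r^{1/2}$, and by \eqref{s2},
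$$
\int_{B_s}|\nabla u|\,dx\le c\,s\,d_s^{1/2},\qquad \int_{B_s}|u||\nabla u|\,dx\le c\,s\big(|a_s|d_s^{1/2}+d_s\big).
$$
Multiplying these by $s^{-3}$ and $s^{-2}$, respectively, and summing over $k$, we get \eqref{s4}.
\end{proof}

Applying \eqref{s2} and \eqref{s3} with centers $0$ and $x$, we see that the mean of $u$ over $B(x,1)$ is at most $c(1+\log\jx)^{1/2}\|u\|_V$ in modulus. The local Poincar\'e and Sobolev inequalities then give
\begin{equation}\label{growth}
\|\jx^{-2}u\|\le c\|u\|_V,\qquad \|\jx^{-1/4}u\|_{L^\infty}\le c(\|u\|_V+\|\nabla\omega\|).
\end{equation}
In particular, $u\mapsto(f,u)$ is continuous on $V$. We will also use that $\Pi$ and $\nabla^2\Delta^{-1}$ are bounded on $L^2(\jx^\alpha dx)$ for $|\alpha|<2$, since these weights are in the class $A_2$; see \cite[Chapter V]{stein}.

\begin{defn}
Let $\mathcal C$ be the set of bounded, sequentially weakly continuous functions on $V$. A Markov semigroup $(P_t)_{t\ge0}$ on $V$ is called weakly Feller if $P_t\mathcal C\subset\mathcal C$ for all $t$. A Borel probability measure $\mu$ on $V$ is invariant if $P_t^*\mu=\mu$ for all $t$.
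\end{defn}

We use the Krylov--Bogolyubov theorem in the following form; see \cite{ms}.

\begin{prop}\label{kb}
Let $(P_t)$ be a measurable, weakly Feller semigroup on $V$, let $u_0\in V$, and put $\mu_T=\frac1T\int_0^TP_t^*\delta_{u_0}dt$. Suppose that $\sup_{T\ge1}\int\|u\|_V^2d\mu_T<\infty$. Then every sequence $T_n\to\infty$ has a subsequence along which $\int\psi\,d\mu_{T_n}\to\int\psi\,d\mu$ for all $\psi\in\mathcal C$, where $\mu$ is an invariant measure.
\end{prop}

We call such a $\mu$ a limit point of $(\mu_T)$. If $\psi$ is an increasing limit of nonnegative elements of $\mathcal C$, for example the square of a continuous seminorm, then along the subsequence
\begin{equation}\label{fatou}
\int\psi\,d\mu\le\liminf_{n\to\infty}\int\psi\,d\mu_{T_n}.
\end{equation}

\section{Random Dynamical Systems}

In this section we solve \eqref{ns}--\eqref{ic} in $V$, path by path. Let $F\in C([0,\infty);Y)$ with $F(0)=0$. Equation \eqref{ns} corresponds to $F(t)=tf+W(t)$. Put $w=\jx^{-1}$, and denote by $\|\cdot\|_w$ the norm of $L^2_w=L^2(w\,dx)$.

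\begin{defn}
A solution is a weakly continuous function $u:[0,\infty)\to V$ such that $\nabla\omega\in L^2_{loc}([0,\infty);L^2)$ and
\begin{equation}\label{sol}
u(t)=u_0+\int_0^t\big(\Delta u-\Pi(u\cdot\nabla u)\big)d\tau+\Pi F(t),\qquad t\ge0.
\end{equation}
\end{defn}

By \eqref{growth}, the integrand belongs to $L^2_{loc}([0,\infty);L^2_w)$. The pressure gradient is thus given by the usual singular integral, which rules out pressures that are linear in $x$. For $u_0\in V_0$, the classical theory \cite{tem} applied to $u-\Pi F$ gives a solution in $C([0,T];H^1)\cap L^2(0,T;H^2)$ for every $T$. We call it the finite energy solution. If $s\ge0$, $G(\tau)=F(\tau)-F(s)$ and $\eta=\omega-\curl G$, it satisfies
\begin{equation}\label{vort}
\partial_\tau\eta=\Delta\omega-u\cdot\nabla\omega=\Delta\eta-u\cdot\nabla\eta+h,\qquad h=\Delta\curl G-u\cdot\nabla\curl G .
\end{equation}

\begin{lem}\label{local}
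Let $u$ be a finite energy solution. For $r\ge1$ and $0\le s\le t$,
\begin{equation}\label{drift}
|a_r(t)-a_r(s)|\le c\int_s^t\Big(\frac{|a_r|d_r^{1/2}+d_r}r+\frac{d_r^{1/2}}{r^2}\Big)d\tau+\frac c{r^2}\|F(t)-F(s)\|_Y .
\end{equation}
If $\|u_0\|_V\le M$ and $\|F\|_Y\le M$ on $[0,T]$, then there is $C=C(M,T)$ such that
\begin{equation}\label{apriori}
\sup_{t\le T}\|u(t)\|_V^2+\int_0^T\|\nabla\omega\|^2dt\le C .
\end{equation}
\end{lem}

\begin{proof}
For a unit vector $e$, the field $b=\Pi(\varphi_re)$ satisfies $|b|\le c(r+|x|)^{-2}$, $|\nabla b|\le c(r+|x|)^{-3}$ and $(u,b)=a_r\cdot e$. Testing \eqref{sol} with $b$, and using \eqref{s4} and $Y\subset L^1$, we obtain \eqref{drift}.

Let $X(t)=2+\sup_{\tau\le t}\|\nabla u(\tau)\|^2$. For fixed $t\le T$, take $r=X(t)^{1/2}$ in \eqref{drift}. Gronwall's lemma on $[0,t]$ gives $|a_r(t)|\le C(|a_r(0)|+X(t)^{1/2})$. By \eqref{s3}, it follows that $\|u(t)\|_V^2\le CX(t)\log X(t)$. On the other hand, \eqref{vort} with $s=0$ and \eqref{growth} yield
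$$
\frac d{dt}\|\eta\|^2+\|\nabla\eta\|^2\le c\big(\|\nabla\curl F\|^2+\|u\curl F\|^2\big)\le C(1+\|u\|_V^2).
$$
Hence $X(t)\le C+C\int_0^tX\log X\,d\tau$, so $X\le C$ on $[0,T]$. This implies \eqref{apriori}.
\end{proof}

\begin{lem}\label{wp}
For every $u_0\in V$ there is a unique solution, and it satisfies \eqref{apriori}. If $u_{0,n}\to u_0$ weakly in $V$ and $F_n\to F$ in $C([0,T];Y)$, then the corresponding solutions satisfy $u_n(t)\to u(t)$ weakly in $V$ for all $t\le T$.
\end{lem}

\begin{proof}
Let $u$ and $\tilde u$ be two solutions with the same data. Then $\theta=u-\tilde u\in H^1(0,T;L^2_w)$, $\theta(0)=0$, and
$$
\partial_t\theta=\Delta\theta-\Pi(u\cdot\nabla\theta)-\Pi(\theta\cdot\nabla\tilde u).
$$
We pair this equation with $w\theta$. First, $(\Delta\theta,w\theta)\le-\|\nabla\theta\|_w^2+c\|\theta\|_w^2$. Next, $\dv\theta=0$ gives $\nabla(1-\Pi)(w\theta)=\nabla^2\Delta^{-1}(\theta\cdot\nabla w)$. Therefore
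$$
(\Pi(u\cdot\nabla\theta),w\theta)=-\frac12\int|\theta|^2u\cdot\nabla w\,dx+\big(\theta\otimes u,\nabla^2\Delta^{-1}(\theta\cdot\nabla w)\big).
$$
The integrations by parts are justified with a cutoff, since $\theta\in L^2_w$, $(1-\Pi)(w\theta)\in L^2(w^{-1}dx)$, and $|u|/|x|\to0$ for a.e.\ $t$. Using the weights $\jx^{-3/2}$ and $\jx^{3/2}$ in the last pairing, we bound the right-hand side in modulus by $c\|\jx^{-1/4}u\|_{L^\infty}\|\theta\|_w^2$. Finally,
$$
|(\Pi(\theta\cdot\nabla\tilde u),w\theta)|\le c\|w^{1/2}\theta\|_{L^4}\|\nabla\tilde u\|_{L^4}\|\theta\|_w
\le\|\nabla\theta\|_w^2+c(1+\|\nabla\tilde u\|_{L^4}^2)\|\theta\|_w^2 .
$$
All coefficients of $\|\theta\|_w^2$ are integrable in time, so $\theta=0$.

Now let $u_n$ be solutions which satisfy \eqref{apriori} uniformly, with data converging as in the statement. Then $u_n\cdot\nabla u_n$ is bounded in $L^2(0,T;L^2_w)$, and $u_n-u_{0,n}-\Pi F_n$ is bounded in $H^1(0,T;L^2_w)\cap L^\infty(0,T;V)$. A subsequence of $u_n$ therefore converges in $C([0,T];L^2_{loc})$, and weakly in $V$ at each time, to some $u$. Along it, $u_n\cdot\nabla u_n\to u\cdot\nabla u$ weakly in $L^2(0,T;L^2_w)$. Hence $u$ satisfies \eqref{sol} and \eqref{apriori}, and by uniqueness the whole sequence converges. Taking first $u_{0,n}\in V_0$, we get existence and \eqref{apriori} for every $u_0\in V$. The same argument then gives the last assertion.
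\end{proof}

We write $\Phi(t,F,u_0)=u(t)$. By Lemma \ref{wp}, $\Phi$ is Borel measurable and
$$
\Phi(t+s,F,u_0)=\Phi\big(t,\,F(s+\cdot)-F(s),\,\Phi(s,F,u_0)\big).
$$
Thus $F(t)=tf+W(t)$ gives a random dynamical system on $V$. Since $F$ has stationary independent increments, $P_t\psi(u_0)=\E\,\psi(\Phi(t,F,u_0))$ is a Markov semigroup. It is weakly Feller by Lemma \ref{wp} and dominated convergence.

\section{Uniform Estimates}

In this section $u$ is a finite energy solution, and we derive estimates whose constants do not depend on time. Let
$$
N(t)=1+\sup\{\|F(s)-F(s')\|_Y:\ s,s'\in[t-1,t+1]\cap[0,\infty)\}.
$$
Dividing an interval $I\subset[0,\infty)$ into $\lceil|I|\rceil$ equal parts, we find that
\begin{equation}\label{osc}
\osc_IF:=\sup_{s,s'\in I}\|F(s)-F(s')\|_Y\le\Big(1+\frac1{|I|}\Big)\int_IN\,dt .
\end{equation}
For $r\ge1$ we measure the vorticity at distance $r$ upstream of the origin by
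$$
m_r=r^{-1/2}\|\omega\|_{L^{4/3}(Q_r)},\qquad Q_r=B\Big(-r\frac{a_r}{|a_r|},\frac r2\Big),
$$
with $m_r=0$ if $a_r=0$. We also put
$$
q_r=|a_r|\big(m_r+|a_r-a_{r/2}|\big),\qquad g_r=d_r+r^{-1/2}N^2 .
$$
By \eqref{s2} and \eqref{s3},
\begin{equation}\label{trivial}
q_r\le c|a_r|d_r^{1/2}.
\end{equation}
The first lemma treats a time interval on which the mean velocity at a large scale is nearly constant.

\begin{lem}\label{sweep}
Let $r\ge1$, $\Lambda\ge8$, $\rho=\Lambda r$ and $U\in\R^2\setminus\{0\}$. Let $I\subset[0,\infty)$ be the union of eleven consecutive intervals, each of length between $0.099\rho/|U|$ and $0.101\rho/|U|$. Denote the earliest of them by $J'$ and the latest by $J$. Assume that
\begin{equation}\label{hyp}
|a_\rho-U|\le\frac{|U|}{100}\ \text{ on } I,\qquad \int_Id_\rho\,dt\le|I||U|^2,\qquad |I|\le2\rho^{5/4}.
\end{equation}
Then
\begin{equation}\label{sweep0}
\int_Jq_r\,dt\le c\,\Lambda^{-1/4}\int_{J'}q_\rho\,dt+c_\Lambda\int_I\big(g_\rho+\rho^{-3}|a_\rho|^2\big)dt .
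\end{equation}
\end{lem}

\begin{proof}
By \eqref{s1} and \eqref{s3}, $d_r\le c_\Lambda d_\rho$ and $|a_r-a_\rho|\le c_\Lambda d_\rho^{1/2}$. At times when $|a_r-U|>|U|/20$ we thus have $|U|+|a_r|\le c_\Lambda d_\rho^{1/2}$, and $q_r\le c_\Lambda d_\rho$ by \eqref{trivial}. It remains to integrate $q_r$ over
$$
J_0=\{t\in J:\ |a_r(t)-U|\le|U|/20\}.
$$
Fix $s\in J'$, and set $e=U/|U|$, $\Gamma=\osc_IF$,
$$
y(t)=-\int_s^ta_\rho\,d\tau,\qquad \mathcal E=\int_I\big(\rho^{-1}d_\rho+\rho^{-2}d_\rho^{1/2}\big)d\tau+\rho^{-2}\Gamma .
$$
We claim that, for $t\in J_0$,
\begin{equation}\label{claim}
m_r(t)+|a_r(t)-a_{r/2}(t)|\le c\,r^{-1/2}\|\omega(s)\|_{L^{4/3}(B(y(t),2r))}+c_\Lambda\mathcal E .
\end{equation}
To prove it, let $G$, $\eta$ and $h$ be as in \eqref{vort}, so that $\eta(s)=\omega(s)$ and $\|G\|_Y\le\Gamma$ on $I$. For $s\le\tau\le t$ let $z(\tau)=-\int_\tau^ta_\rho$. Then
$$
z'=a_\rho,\qquad z(s)=y(t),\qquad z(t)=0,\qquad z\cdot e\le0,\qquad |z|\le1.13\rho .
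$$

We first estimate $m_r(t)$. Choose $\chi_0\in C_c^\infty(B_{3/4})$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_{1/2}$, and let
$$
\chi(x,\tau)=\chi_0\Big(\frac{x-z(\tau)}r+\frac{a_r(t)}{|a_r(t)|}\Big).
$$
Then $\chi(\cdot,t)=1$ on $Q_r(t)$, and $\chi(\cdot,s)$ is supported in $B(y(t),2r)$. Since $t\in J_0$, we have $e\cdot a_r(t)/|a_r(t)|\ge0.9$. Hence $\chi(\cdot,\tau)$ is always supported in the annulus $\mathcal O=\{r/8\le|x|\le2\rho\}$, where
\begin{equation}\label{ann}
\|\omega\|_{L^2(\mathcal O)}\le c_\Lambda d_\rho^{1/2},\qquad
\|u-a_\rho\|_{L^4(\mathcal O)}\le c\rho^{1/2}d_\rho^{1/2},\qquad
\|G\|_{H^3(\mathcal O)}\le c_\Lambda\rho^{-4}\Gamma .
\end{equation}
Let $H(\tau)=\int\chi^4|\eta|^{4/3}dx$. By \eqref{vort}, convexity and $\partial_\tau\chi=-a_\rho\cdot\nabla\chi$,
\begin{align*}
H'&\le\int|\eta|^{4/3}\big((u-a_\rho)\cdot\nabla\chi^4+\Delta\chi^4\big)dx+\frac43\int\chi^4|\eta|^{1/3}|h|\,dx\\
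&\le cH^{1/4}\big\|\,r^{-1}|u-a_\rho||\eta|+r^{-2}|\eta|+|h|\,\big\|_{L^{4/3}(\mathcal O)} .
\end{align*}
This computation, and the division by $H^{1/4}$ below, are justified by replacing $|\eta|$ with $(\eta^2+\kappa^2)^{1/2}$ and letting $\kappa\to0$ after integration in time. From \eqref{ann} and H\"older's inequality we get
$$
r^{-1/2}(H^{3/4})'\le c_\Lambda\Big(\rho^{-1}d_\rho+\rho^{-2}d_\rho^{1/2}+\rho^{-4}\Gamma\big(1+|a_\rho|+d_\rho^{1/2}\big)\Big).
$$
By \eqref{hyp}, $\int_I(1+|a_\rho|+d_\rho^{1/2})d\tau\le c\rho^{5/4}$. Also $r^{-1/2}\|\curl G(t)\|_{L^{4/3}(\mathcal O)}\le c_\Lambda\rho^{-4}\Gamma$. Integrating over $[s,t]$, we obtain the bound for $m_r(t)$ in \eqref{claim}.

We next estimate $a_r(t)-a_{r/2}(t)$. The function $\varphi-\varphi_{1/2}$ is radial and has zero integral, so it equals $\Delta\psi$ for some $\psi\in C_c^\infty(B_1)$. Let $k(x,\tau)=r^{-1}(\nabla^\perp\psi)((x-z(\tau))/r)$. Since $\Delta u=\nabla^\perp\omega$, we have
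$$
a_r(t)-a_{r/2}(t)=-\int\omega(t)k(\cdot,t)\,dx .
$$
The support of $k(\cdot,\tau)$ lies in $B_{2\rho}$, and $|\nabla^jk|\le cr^{-1-j}$ for $j\le2$. The first form of \eqref{vort} gives
$$
\frac d{d\tau}\int\eta k\,dx=\int\omega\big((u-a_\rho)\cdot\nabla k+\Delta k\big)dx+\int(\curl G)\,a_\rho\cdot\nabla k\,dx .
$$
By \eqref{s2}, the first integral on the right is bounded by $c_\Lambda(\rho^{-1}d_\rho+\rho^{-2}d_\rho^{1/2})$. After an integration by parts, the second is bounded by $cr^{-3}|a_\rho|\Gamma$, and $\int_I|a_\rho|\,d\tau\le c\rho$. In the same way, $|\int k\curl G\,dx|\le cr^{-2}\Gamma$. Finally, $k(\cdot,s)$ is supported in $B(y(t),r)$ and $\|k\|_{L^4}\le cr^{-1/2}$. Integration over $[s,t]$ now completes the proof of \eqref{claim}.

For $t\in J$ we have $0.891\rho\le|U|(t-s)\le1.111\rho$, and so $|y(t)+\rho e|\le\rho/8$. Since $|a_\rho(s)/|a_\rho(s)|-e|\le1/50$ and $2r\le\rho/4$, it follows that
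$$
B(y(t),2r)\subset Q_\rho(s).
$$
Moreover $y'\cdot e\le-0.99|U|$, so a given point belongs to $B(y(t),2r)$ for a set of times of measure at most $5r/|U|$. By H\"older's inequality and Fubini's theorem,
$$
|U|\int_Jr^{-1/2}\|\omega(s)\|_{L^{4/3}(B(y(t),2r))}dt
\le|U|r^{-1/2}|J|^{1/4}\Big(\frac{5r}{|U|}\Big)^{3/4}\rho^{1/2}m_\rho(s)\le c\Lambda^{-1/4}\rho\,m_\rho(s).
$$
Since $|a_r|\le2|U|$ on $J_0$, \eqref{claim} implies
$$
\int_{J_0}q_r\,dt\le c\Lambda^{-1/4}\rho\,m_\rho(s)+c_\Lambda\rho\,\mathcal E .
$$
We average this inequality over $s\in J'$. As $\rho/|J'|\le c|a_\rho(s)|$, the first term gives the first term of \eqref{sweep0}. For the second term we use $\rho^{-1}d_\rho^{1/2}\le g_\rho$ and, by \eqref{osc} and \eqref{hyp},
$$
\rho^{-1}\Gamma\le c\int_I\big(\rho^{-1}N+\rho^{-2}|a_\rho|N\big)dt\le c\int_I\big(g_\rho+\rho^{-3}|a_\rho|^2\big)dt .
$$
This proves \eqref{sweep0}.
\end{proof}

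From now on $\Lambda\ge8$ is a fixed dyadic number for which the factor $c\Lambda^{-1/4}$ in \eqref{sweep0} is at most $1/2$. Thus $c_\Lambda$ is an absolute constant. We next remove the assumption \eqref{hyp}, and obtain a uniform estimate on the tails
$$
S_R=\sum_{r\ge R}|a_r||a_r-a_{r/2}| .
$$
We denote by $A$ the supremum of $|a_r|$ over dyadic $r$. Note that $|a_r|\le c\|u\|/r$, so $A\le c\|u\|$.

\begin{lem}\label{tail}
For every $T>0$ and every dyadic $R$,
\begin{equation}\label{tail0}
\int_0^TS_R\,dt\le c\int_0^T\Big(D_R+R^{-1/2}(N^2+A^2)+(1+t)^{-8/5}\|u\|^2\Big)dt .
\end{equation}
\end{lem}

\begin{proof}
Let $r$ be dyadic, $\rho=\Lambda r$ and $\ell=\rho/10$. Let $\varepsilon\in(0,1)$ be a small absolute constant. Starting at $T$ and moving backward, we choose adjacent intervals $K_1,\dots,K_n\subset[0,T]$ with
$$
|K_i|\int_{K_i}\big(|a_\rho|^2+\varepsilon^{-2}g_\rho\big)dt=\ell^2
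$$
for as long as this is possible. The integrand is bounded on $[0,T]$, so $0\le n<\infty$. For the remaining initial interval $K_{n+1}$, the left-hand side is less than $\ell^2$. Since $g_\rho\ge\rho^{-1/2}$, we have
\begin{equation}\label{len}
|K_i|\le\rho^{5/4}/10,\qquad 1\le i\le n+1 .
\end{equation}

For $i\le n$ put $\lambda_i=\ell/|K_i|$, so that the mean of $|a_\rho|^2+\varepsilon^{-2}g_\rho$ over $K_i$ is $\lambda_i^2$. The means of $|a_\rho|^2$, $d_\rho$ and $N^2$ are then at most $\lambda_i^2$, $\varepsilon^2\lambda_i^2$ and $\rho^{1/2}\varepsilon^2\lambda_i^2$, respectively. By \eqref{drift}, \eqref{osc} and \eqref{len}, the oscillation of $a_\rho$ on $K_i$ is at most
$$
c\rho^{-1}|K_i|\varepsilon\lambda_i^2+c\rho^{-2}|K_i|\varepsilon\lambda_i+c\rho^{-2}(1+|K_i|)\rho^{1/4}\varepsilon\lambda_i\le c\varepsilon\lambda_i .
$$
In particular, $|a_\rho|\le(1+c\varepsilon)\lambda_i$ on $K_i$. We call $i$ regular if $\int_{K_i}g_\rho\,dt\le\varepsilon^3\lambda_i^2|K_i|$. In that case the mean of $|a_\rho|^2$ is at least $(1-\varepsilon)\lambda_i^2$, and so $|a_\rho|\ge(1-c\varepsilon)\lambda_i$ on $K_i$. Looking at the common endpoint of $K_i$ and $K_{i+1}$, we find for $i<n$ that
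\begin{equation}\label{nb}
\lambda_i\le(1+c\varepsilon)\lambda_{i+1}\ \text{ if $i$ is regular},\qquad
\lambda_{i+1}\le(1+c\varepsilon)\lambda_i\ \text{ if $i+1$ is regular}.
\end{equation}
We now estimate $\int_{K_i}q_r\,dt$ in three cases. In the last two we use $q_r\le c(|a_\rho|^2+d_\rho)$, which follows from \eqref{trivial}, \eqref{s1} and \eqref{s3}.

Suppose first that $i\le n-10$ and that $i,\dots,i+10$ are all regular. Let $U$ be a value of $a_\rho$ on $K_i$, and let $I=K_i\cup\dots\cup K_{i+10}$. By \eqref{nb}, $|\lambda_j-|U||\le c\varepsilon|U|$ for $i\le j\le i+10$, and $|a_\rho-U|\le c\varepsilon|U|$ on $I$. If $\varepsilon$ is small enough, all assumptions of Lemma \ref{sweep} hold, and
$$
\int_{K_i}q_r\,dt\le\frac12\int_{K_{i+10}}q_\rho\,dt+c\int_I\big(g_\rho+\rho^{-3}A^2\big)dt .
$$

Suppose next that $i\le n-10$ and that $j$ is the smallest index in $[i,i+10]$ which is not regular. For small $\varepsilon$, \eqref{nb} gives $\lambda_i\le2\lambda_j$. Hence
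$$
\int_{K_i}q_r\,dt\le c\,\ell\lambda_i\le c\,\ell\lambda_j=c\lambda_j^2|K_j|\le c\varepsilon^{-3}\int_{K_j}g_\rho\,dt .
$$

Finally, the intervals $K_i$ with $n-10<i\le n+1$ lie in $[0,2\rho^{5/4}]$ by \eqref{len}. On them we use $q_r\le c(\rho^{-2}\|u\|^2+d_\rho)$.

We fix $\varepsilon$ and add these estimates. Each interval occurs at most once in the terms with $q_\rho$, and a bounded number of times in the others. Therefore
$$
\int_0^Tq_r\,dt\le\frac12\int_0^Tq_{\Lambda r}\,dt+c\int_0^T\Big(d_r+r^{-1/2}(N^2+A^2)+r^{-2}\|u\|^21_{\{t\le2(\Lambda r)^{5/4}\}}\Big)dt .
$$
Now sum over dyadic $r\ge R$. The sum on the left is finite, because $q_r\le cr^{-1}\|u\|\|\nabla u\|$. So it absorbs the first term on the right. The sum of $r^{-2}$ over dyadic $r$ with $2(\Lambda r)^{5/4}\ge t$ is at most $c(1+t)^{-8/5}$. Together with \eqref{s1} and $S_R\le\sum_{r\ge R}q_r$, this gives \eqref{tail0}.
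\end{proof}

The next lemma contains \eqref{hardy0}, by the Poincar\'e inequality on $B_1$.

\begin{lem}\label{hardy}
For every $T>0$,
\begin{equation}\label{hardy1}
\int_0^T(A^2+S_1)\,dt\le c\int_0^T\Big(\|\nabla u\|^2+N^2+(1+t)^{-8/5}\|u\|^2\Big)dt .
\end{equation}
\end{lem}

\begin{proof}
We have $|a_{r/2}|^2-|a_r|^2\le2|a_r||a_r-a_{r/2}|+|a_r-a_{r/2}|^2$, and $a_r\to0$ as $r\to\infty$ since $u\in L^2$. Summing and using \eqref{s1} and \eqref{s3}, we find that
\begin{equation}\label{tele}
|a_s|^2\le2S_R+cD_R\quad\text{for all dyadic } s\ge R .
\end{equation}
By \eqref{s3} it follows that $A^2\le4S_R+c(1+\log R)\|\nabla u\|^2$. We integrate this in time and apply \eqref{tail0}. If $R$ is a sufficiently large absolute constant, the term $cR^{-1/2}A^2$ is absorbed, and we get the bound for $A^2$. The bound for $S_1$ then follows from \eqref{tail0} with $R=1$.
\end{proof}

We return to $F(t)=tf+W(t)$, and put $\sigma^2=\E\|\Pi W(1)\|^2$. For $u_0\in V_0$, It\^o's formula gives the usual energy equation
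\begin{equation}\label{energy}
\E\|u(t)\|^2+2\,\E\int_0^t\|\nabla u\|^2d\tau=\|u_0\|^2+2\,\E\int_0^t(f,u)\,d\tau+\sigma^2t ,
\end{equation}
in which all terms are finite.

\begin{lem}\label{mean}
Assume that $f\in Y$ and that $W$ is a Wiener process in $Y$. There is a constant $C$, depending only on $f$ and the law of $W$, such that for all $u_0\in V_0$ and $T>0$,
\begin{equation}\label{mean0}
\E\|u(T)\|^2+\E\int_0^T\big(\|u\|_V^2+A^2+S_1\big)dt\le C\big(T+\|u_0\|^2\big).
\end{equation}
\end{lem}

\begin{proof}
Let $Z=\E\int_0^T(\|\nabla u\|^2+A^2+S_1)dt$. It is finite, since $A^2+S_1\le c\|u\|^2$. We have $\|u\|_V^2\le A^2+\|\nabla u\|^2$, and $|(f,u)|\le C\|u\|_V$ by \eqref{growth}. So \eqref{energy} gives
\begin{equation}\label{mean1}
\sup_{t\le T}\E\|u(t)\|^2+\E\int_0^T\|\nabla u\|^2dt\le C\big(\|u_0\|^2+T+\sqrt{TZ}\,\big).
\end{equation}
By Doob's inequality, $\E N(t)^2\le C$ for all $t$. Since $(1+t)^{-8/5}$ is integrable, \eqref{hardy1} and \eqref{mean1} imply $Z\le C(\|u_0\|^2+T+\sqrt{TZ})$. Hence $Z\le C(\|u_0\|^2+T)$, which with \eqref{mean1} proves \eqref{mean0}.
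\end{proof}

\section{Invariant Measures}

In this section we construct an invariant measure for $(P_t)$ and describe its behavior at infinity. We first show that, in general, it cannot have finite mean energy.

\begin{lem}\label{nofinite}
If $(P_t)$ has an invariant measure $\mu$ with $\int\|u\|^2d\mu<\infty$, then $\int f\,dx=0$ and $\int W(1)\,dx=0$ almost surely.
\end{lem}

\begin{proof}
Let $u(0)$ have law $\mu$ and be independent of $W$. Given $e\in\R^2$, choose a solenoidal $\beta\in C_c^\infty$ which equals $e$ near the origin, and let $\beta_R(x)=\beta(x/R)$. By \eqref{sol},
$$
(F(T),\beta_R)=(u(T)-u(0),\beta_R)-\int_0^T\big((u\otimes u,\nabla\beta_R)+(u,\Delta\beta_R)\big)dt .
$$
The fields $\beta_R/R$ are bounded and tend weakly to zero in $L^2$, so $\int|(u,\beta_R)|\,d\mu=o(R)$. The expected modulus of the time integral is at most $CT/R$, with $C=C(\mu,\beta)$. Taking $R=K\sqrt T$, we get
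$$
\limsup_{T\to\infty}T^{-1/2}\,\E|(F(T),\beta_R)|\le C/K\qquad\text{for every } K>0 .
$$
The variable $T^{-1/2}(F(T),\beta_R)$ is Gaussian, with mean $\sqrt T(f,\beta_R)$ and variance $\E(W(1),\beta_R)^2$. Since $(g,\beta_R)\to e\cdot\int g\,dx$ for $g\in Y$, both $e\cdot\int f\,dx$ and $\E(e\cdot\int W(1)\,dx)^2$ must vanish.
\end{proof}

\begin{lem}\label{limit}
Let $u\in V$ and $S_1(u)<\infty$. Then $a_r$ converges to a vector $u_\infty\in\R^2$ as $r\to\infty$, and
\begin{equation}\label{lim0}
\lim_{r\to\infty}r^{-2}\int_{B_r}|u-u_\infty|^2dx=0 .
\end{equation}
\end{lem}

\begin{proof}
We have $\big||a_r|a_r-|a_{r/2}|a_{r/2}\big|\le2|a_r||a_r-a_{r/2}|+|a_r-a_{r/2}|^2$, and the right-hand side is summable over dyadic $r$. The map $a\mapsto|a|a$ is a homeomorphism of $\R^2$, so $a_r$ converges along dyadic $r$. Since $d_r\to0$, the remaining assertions follow from \eqref{s3} and \eqref{s2}.
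\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Assume that $f\in Y$ and that $W$ is a Wiener process in $Y$. Then the Markov semigroup of \eqref{ns} has an invariant measure on $V$. More precisely, for every $u_0\in V_0$ the averaged laws $\mu_T$ of the solution have limit points as $T\to\infty$. Every limit point $\mu$ is invariant and has the following properties.

{\rm(i)} $\int\|u\|_V^2d\mu\le C$, where $C$ depends only on $f$ and the law of $W$.

{\rm(ii)} For $\mu$-a.e.\ $u$ there is $u_\infty\in\R^2$ such that \eqref{lim0} holds.

{\rm(iii)} The defect in the energy equation,
$$
\delta(\mu)=\frac{\sigma^2}2+\int(f,u)\,d\mu-\int\|\nabla u\|^2d\mu ,
$$
is nonnegative, and $\int|u_\infty|^2d\mu\le c\,\delta(\mu)$.
\end{thm}

\begin{proof}
The semigroup is weakly Feller by Section 3. By Lemma \ref{mean},
\begin{equation}\label{final}
\int\big(\|u\|_V^2+A^2+S_1\big)d\mu_T\le C\big(1+\|u_0\|^2/T\big).
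\end{equation}
Proposition \ref{kb} shows that limit points exist and are invariant. Let $\mu$ be the limit of $\mu_n=\mu_{T_n}$. Each $a_r$ is a continuous linear function on $V$, so \eqref{fatou} applies to $S_1$ as well as to $\|u\|_V^2$. Thus \eqref{final} gives (i) and $\int S_1d\mu<\infty$, and (ii) follows from Lemma \ref{limit}.

The function $(f,u)$ is weakly continuous, and uniformly integrable by \eqref{final}. Dividing \eqref{energy} at $t=T_n$ by $2T_n$, we obtain
$$
\limsup_{n\to\infty}\int\|\nabla u\|^2d\mu_n\le\delta(\mu)+\int\|\nabla u\|^2d\mu .
$$
By \eqref{fatou}, $\delta(\mu)\ge0$. Since $\|\nabla u\|^2-D_R$ is the square of a continuous seminorm, \eqref{fatou} also gives
\begin{equation}\label{loss}
\limsup_{n\to\infty}\int D_R\,d\mu_n\le\delta(\mu)+\int D_R\,d\mu .
\end{equation}
By \eqref{mean0}, $\E\int_0^T(1+t)^{-8/5}\|u\|^2dt=O(T^{2/5})$. Combining \eqref{fatou}, \eqref{tele}, \eqref{tail0}, \eqref{final} and \eqref{loss}, we find for dyadic $R$ that
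$$
\int|a_R|^2d\mu\le\liminf_{n\to\infty}\int(2S_R+cD_R)\,d\mu_n\le c\,\delta(\mu)+c\int D_R\,d\mu+CR^{-1/2}.
$$
As $R\to\infty$, $\int D_R\,d\mu\to0$ by dominated convergence, and $a_R\to u_\infty$ for $\mu$-a.e.\ $u$. Fatou's lemma now gives (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ami} C. J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, {\it Acta Math.} 161 (1988), 71--130.

\bibitem{ball} J. M. Ball, Global attractors for damped semilinear wave equations, {\it Discrete Contin. Dyn. Syst.} 10 (2004), 31--52.

\bibitem{bef} H. Bessaih and B. Ferrario, Inviscid limit of stochastic damped 2D Navier--Stokes equations, {\it Nonlinearity} 27 (2014), 1--15.

\bibitem{brf} Z. Brze\'zniak and B. Ferrario, Stationary solutions for stochastic damped Navier--Stokes equations in $\R^d$, {\it Indiana Univ. Math. J.} 68 (2019), 105--138.

\bibitem{bl} Z. Brze\'zniak and Y. Li, Asymptotic compactness and absorbing sets for 2D stochastic Navier--Stokes equations on some unbounded domains, {\it Trans. Amer. Math. Soc.} 358 (2006), 5587--5629.

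\bibitem{bmo} Z. Brze\'zniak, E. Motyl and M. Ondrej\'at, Invariant measure for the stochastic Navier--Stokes equations in unbounded 2D domains, {\it Ann. Probab.} 45 (2017), 3145--3201.

\bibitem{fla} F. Flandoli, Dissipativity and invariant measures for stochastic Navier--Stokes equations, {\it NoDEA} 1 (1994), 403--423.

\bibitem{gw} D. Gilbarg and H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral, {\it Ann. Scuola Norm. Sup. Pisa} (4) 5 (1978), 381--404.

\bibitem{gkr} J. Guillod, M. Korobkov and X. Ren, Existence and uniqueness for plane stationary Navier--Stokes equations with compactly supported force, {\it Comm. Math. Phys.} 397 (2023), 729--762.

\bibitem{hm} M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, {\it Ann. of Math.} 164 (2006), 993--1032.

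\bibitem{kpr} M. Korobkov, K. Pileckas and R. Russo, On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains, {\it Arch. Ration. Mech. Anal.} 233 (2019), 385--407.

\bibitem{ks} S. Kuksin and A. Shirikyan, {\it Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem{ms} B. Maslowski and J. Seidler, On sequentially weakly Feller solutions to SPDE's, {\it Rend. Lincei Mat. Appl.} (9) 10 (1999), 69--78.

\bibitem{nz} V. Nersesyan and M. Zhao, Polynomial mixing for the white-forced Navier--Stokes system in the whole space, preprint, 2024.

\bibitem{rosa} R. Rosa, The global attractor for the 2D Navier--Stokes flow on some unbounded domains, {\it Nonlinear Anal.} 32 (1998), 71--85.

\bibitem{stein} E. M. Stein, {\it Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{tem} R. Temam, {\it Navier--Stokes Equations: Theory and Numerical Analysis}, North-Holland, 1977.

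\bibitem{wang} B. Wang, Asymptotic behavior of stochastic wave equations with critical exponents on $\R^3$, {\it Trans. Amer. Math. Soc.} 363 (2011), 3639--3663.

\end{thebibliography}

\end{document}
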